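\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\def\G{{\mathbb G}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\E{{\mathbb E}}
\def\eps{\epsilon}
\def\one{{\mathbf 1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\begin{document}
\title[Discrete singular Radon transforms on nilpotent groups]{Discrete singular Radon transforms on nilpotent groups: an elementary proof of $L^2$ boundedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ionescu, Magyar, and Wainger proved that singular Radon transforms along polynomial sequences in discrete nilpotent groups of step 2 are bounded on $L^2$. We give a short, self-contained proof, by induction on the dimension of the group. It uses no almost orthogonality lemma and no major arc asymptotics, and its only arithmetic input is Dirichlet's approximation theorem. The same proof applies to nilpotent groups of any step.
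\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

Let $A$ be a polynomial sequence in a discrete nilpotent group $\G$, and let $K$ be a Calder\'on--Zygmund kernel on the line (the definitions are recalled below). This paper is about the following question, which is Problem 3 in \cite{IMW}.
\medskip

{\bf Problem.} Is the singular Radon transform
\begin{equation}\label{defH}
Hf(g)=\sum_{n\in\Z}K(n)f(A(n)^{-1}\cdot g),\qquad g\in\G,
\end{equation}
bounded on $L^2(\G)$?
\medskip

For the continuous theory we refer to \cite{CNSW}. When $\G$ is commutative, the $L^2$ bound goes back to Arkhipov and Oskolkov \cite{AO}, and Ionescu and Wainger \cite{IW} extended it to $L^p$, $1<p<\infty$. Some non-commutative operators, whose nonlinear part lies in the central variables, were treated in \cite{SW} and \cite{IMSW}.

Ionescu, Magyar, and Wainger \cite{IMW} answered the question for all polynomial sequences in groups of step $2$. Their proof has three substantial parts: a Weyl inequality in many variables, obtained by the method of Davenport and Birch; a description of the kernels of long products of dyadic pieces of $H$ and $H^\ast$, obtained by the circle method; and a new almost orthogonality lemma, needed because the Cotlar--Stein lemma does not suffice. Maximal and pointwise ergodic theorems in step $2$ were later proved by Ionescu, Magyar, Mirek, and Szarek \cite{IMMS}, using the same Weyl inequality. Accounts of these methods can be found in \cite{IMMS2} and \cite{LMS}, where groups of higher step are left for future work.

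We keep the setting of \cite{IMW}.

\begin{definition}\label{MainDef}
A discrete nilpotent group of step $k$ is a discrete co-compact subgroup $\G$ of a connected, simply connected nilpotent Lie group $\G^\#$ of step $k$. For $A:\Z\to\G$ put $DA(n)=A(n)^{-1}A(n+1)$. We call $A$ a polynomial sequence if $A(0)=1$ and $D^{k_0}A\equiv1$ for some $k_0\geq1$.
\end{definition}

By a Calder\'on--Zygmund kernel we mean a $C^1$ function $K:\R\to\R$ with
\begin{equation}\label{CZ}
(1+|t|)|K(t)|+(1+|t|)^2|K'(t)|\leq1,\qquad\Big|\int_{-N}^NK(t)\,dt\Big|\leq1
\end{equation}
for all $t\in\R$ and $N\geq0$. If $A$ is a polynomial sequence then $\log A$ is an ordinary polynomial with values in the Lie algebra of $\G^\#$, see Lemma \ref{logA}.

\begin{theorem}\label{Main1}
Let $\G$ be a discrete nilpotent group of step $k\geq1$, let $A:\Z\to\G$ be a polynomial sequence, and let $K$ satisfy \eqref{CZ}. Denote by $H^Nf$ the part of the sum \eqref{defH} with $|n|\leq N$. Then, for every finitely supported $f:\G\to\mathbb C$,
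\begin{equation*}
\|Hf\|_{L^2(\G)}\leq\sup_{N\geq1}\|H^Nf\|_{L^2(\G)}\leq C\|f\|_{L^2(\G)},
\end{equation*}
where $C$ depends only on $k$ and on the degree of $\log A$.
\end{theorem}

The first inequality is Fatou's lemma.\footnote{A nonconstant polynomial takes each value finitely often, so the sum \eqref{defH} is finite unless $A\equiv1$. In that trivial case $Hf$ means $\lim H^Nf$, whenever the limit exists.} The case $k=2$ is the main theorem of \cite{IMW}. We have not found the case $k\geq3$ in the literature; it is included because it requires no additional argument. The proof is specific to $L^2$, and we make no claim about maximal functions.

Here is the idea. We pass to a universal group, split $K$ into dyadic pieces $K_j$, and allow $K_j(n)$ to be multiplied by a $q$-periodic sequence of matrices of norm at most $1$. For the resulting operators $H_j$ we prove that
\begin{equation}\label{idea}
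\max_{j\in J}\|H_j\|\leq\eps\leq 1\qquad\Longrightarrow\qquad\Big\|\sum_{j\in J}H_j\Big\|\lesssim\eps\log(2q/\eps)
\end{equation}
for every finite set $J$ of scales. This statement can be proved one coordinate at a time. Take the Fourier transform in one central variable, fix the frequency $\theta$, and group the scales into blocks according to how well $\theta$ is approximated by rationals at each scale. A Weyl inequality shows that the norms of the pieces decay geometrically from block to block. Inside a block, after discarding a few scales, we may replace $\theta$ by a fraction. But a rational frequency only contributes another periodic matrix factor, so \eqref{idea} for a group of smaller dimension applies to the block.

The Weyl inequality is also proved one coordinate at a time. If the random walk generated by the polynomial sequence is well spread modulo the last coordinate, then the Cauchy--Schwarz inequality and one commutation relation give the Weyl inequality for that coordinate. By Plancherel's theorem, the walk is then well spread in the whole group.

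Several ingredients come from earlier work. The closest in method is the paper of Stein and Wainger \cite{SW} (see also Pierce \cite{Pi}, and Ricci and Stein \cite{RS} for the continuous model). There too the scales are sorted by rational approximations of a fixed frequency, the operators are localized to translated balls, and a finite-dimensional tensor factor is split off. The universal group and the high powers of $T^\ast T$ are used as in \cite{IMW}, and a descent along the central series appears in \cite{IMMS}. Playing an $L^2$ bound for a random walk against the small average size of matrix coefficients is an idea familiar from finite groups \cite{SX}, \cite{BG}, \cite{Go}. What is new here, as far as we know, is the inductive statement \eqref{idea} and the inductive proof of the Weyl inequality.

Section \ref{transference} reduces Theorem \ref{Main1} to the universal group. Section \ref{twisted} collects three properties of the operators at a fixed frequency, from which we derive \eqref{idea} in section \ref{proofthm}. The third property is the Weyl inequality, and its proof is given in section \ref{oscil}.

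\section{Transference to a universal group}\label{transference}

From the theory of nilpotent Lie groups we need only exponential coordinates and the Baker--Campbell--Hausdorff formula, see \cite[Chapter 1]{CG}.

\begin{lemma}\label{logA}
If $A$ is a polynomial sequence then $A(n)=\exp(nY_1+\ldots+n^dY_d)$ for some $d\geq1$ and some $Y_1,\ldots,Y_d$ in the Lie algebra of $\G^\#$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{logA}]
Use exponential coordinates with respect to a basis adapted to the lower central series. Then $[x\cdot y]_i-x_i-y_i$ is a polynomial in the coordinates of $x$ and $y$ of index less than $i$. Suppose that $B$ is a sequence for which $DB$ has polynomial coordinates. Since $B(n+1)=B(n)\cdot DB(n)$, induction on $i$ shows that $B_i(n+1)-B_i(n)$, and hence $B_i(n)$, is a polynomial. Apply this to $B=D^{k_0-1}A,\ldots,DA,A$ in turn.
\end{proof}

From now on $k$ and $d$ are fixed, and all constants may depend on them. The letter $N$ denotes a positive integer.

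Consider the free nilpotent Lie algebra of step $k$ on generators $E_1,\ldots,E_d$. It is graded by the length of brackets. Extend the generators to a basis $E_1,\ldots,E_{m_0}$, listed by nondecreasing length, such that for every $m>d$
\begin{equation}\label{bracket}
E_m=[E_i,E_{i'}]\qquad\text{for some }i,i'<m.
\end{equation}
The structure constants are rational. Define weights by $w_m=m$ for $m\leq d$ and $w_m=w_i+w_{i'}$ for $m>d$. The dilations $E_m\mapsto\lambda^{w_m}E_m$, $\lambda>0$, are automorphisms.

Let $L$ be a positive integer and identify $x\in\R^{m_0}$ with $\exp(L\sum x_mE_m)$. The Baker--Campbell--Hausdorff formula gives
\begin{equation}\label{law}
[x\cdot y]_m=x_m+y_m+R_m(x,y),\qquad x^{-1}=-x,
\end{equation}
where $R_m$ is a polynomial in the variables $x_i,y_i$ with $i<m$. Every monomial of $R_m$ has weight $w_m$ and involves both $x$ and $y$. The coefficient of a monomial of degree $p\geq2$ is $L^{p-1}$ times a fixed rational number, so we can fix $L$ such that all coefficients are integers.\footnote{For $k=2$ one can take $L=2$. Then $R_m=0$ for $m\leq d$, and $R_m(x,y)=x_iy_{i'}-x_{i'}y_i$ for $m,i,i'$ as in \eqref{bracket}.}

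For $0\leq m\leq m_0$ let $\G_m$ be the set $\Z^m$, with the group law given by the first $m$ coordinates of \eqref{law}. Thus $\G_0$ is trivial, and $\G_m$ is the additive group $\Z^m$ for $m\leq d$. If $m>d$ and $i,i'$ are as in \eqref{bracket}, the unit coordinate vectors $g_1,\ldots,g_m$ of $\G_m$ satisfy
\begin{equation}\label{comm}
g_i\cdot g_{i'}=g_m^L\cdot g_{i'}\cdot g_i.
\end{equation}
Indeed, brackets longer than $E_m$ do not affect the first $m$ coordinates, so $g_i\cdot g_{i'}$ and $g_{i'}\cdot g_i$ are the vectors $g_i+g_{i'}\pm(L/2)g_m$.

Let $A_m(n)\in\G_m$ consist of the first $m$ coordinates of $(n,n^2,\ldots,n^d,0,\ldots,0)$. In each group $\G_m$ the boxes $B_N=\{x:|x_i|\leq N^{w_i}\text{ for all }i\}$ satisfy
\begin{equation}\label{boxes}
|B_N|\approx N^{w_1+\ldots+w_m},\qquad B_N\cdot B_N\subseteq B_{CN},\qquad A_m(n)\in B_N\ \text{ if }|n|\leq N.
\end{equation}

\begin{theorem}\label{Main2}
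The operators
\begin{equation*}
F\mapsto\sum_{|n|\leq N}K(n)F(x\cdot A_{m_0}(n))
\end{equation*}
are bounded on $L^2(\G_{m_0})$, uniformly in $N$ and in $K$ satisfying \eqref{CZ}.
\end{theorem}

Theorem \ref{Main1} follows by Calder\'on's transference argument \cite{Ca}. The Lie algebra morphism with $LE_i\mapsto Y_i$, $i\leq d$, induces a group morphism $\Phi:\G_{m_0}\to\G^\#$ with $\Phi(A_{m_0}(n))=A(n)$. Extend $f$ and $H^Nf$ by zero to $\G^\#$, and for $g\in\G^\#$ put $F_g(x)=\one_{B_{CN}}(x)f(\Phi(x)^{-1}g)$. Then
\begin{equation*}
\sum_{|n|\leq N}K(n)F_g(x\cdot A_{m_0}(n))=H^Nf(\Phi(x)^{-1}g)\qquad\text{for }x\in B_N.
\end{equation*}
Apply Theorem \ref{Main2} to $F_g$, square, and sum over the finitely many $g$ with $F_g\neq0$. The result is $|B_N|\,\|H^Nf\|_{L^2(\G)}^2\lesssim|B_{CN}|\,\|f\|_{L^2(\G)}^2$, which suffices by \eqref{boxes}.

\section{The twisted operators: identities and estimates}\label{twisted}

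Let $c$ be a finitely supported sequence of operators on a finite-dimensional Hilbert space $\mathcal V$. No constant below depends on $\mathcal V$. For $F\in L^2(\G_m;\mathcal V)$ put
\begin{equation*}
T_m[c]F(x)=\sum_nc(n)F(x\cdot A_m(n)).
\end{equation*}

Fix $m\geq1$, and write $w=w_m$, $R=R_m$, and $e(t)=e^{2\pi it}$. We regard $\G_m$ as $\G_{m-1}\times\Z$, with $(x,t)\cdot(y,s)=(x\cdot y,t+s+R(x,y))$. Let $\theta\in\R$. On functions of the form $e(\theta t)f(x)$, right translation by $(y,s)$ and left translation by $(z,0)$ act by
\begin{equation}\label{pi}
\begin{split}
\pi_\theta(y,s)f(x)&=e\big(\theta(s+R(x,y))\big)f(x\cdot y),\\
\tau_zf(x)&=e(\theta R(z,x))f(z\cdot x).
\end{split}
\end{equation}
Hence $\pi_\theta$ is a unitary representation of $\G_m$ on $L^2(\G_{m-1})$, it commutes with every $\tau_z$, and $\pi_\theta(0,s)=e(\theta s)$. Define the twisted operators
\begin{equation*}
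T^\theta[c]=\sum_nc(n)\otimes\pi_\theta(A_m(n))\qquad\text{on }L^2(\G_{m-1};\mathcal V).
\end{equation*}
The Fourier transform in $t$ turns $T_m[c]$ into the family $T^\theta[c]$, so
\begin{equation}\label{planch}
\|T_m[c]\|=\operatorname*{ess\,sup}_{\theta\in[0,1]}\|T^\theta[c]\|.
\end{equation}

Our first lemma allows us to move the frequency.

\begin{lemma}\label{move}
If $c$ is supported in $[-N,N]$ and $\theta,\theta'\in\R$, then
\begin{equation*}
\|T^\theta[c]\|\lesssim\|T^{\theta'}[c]\|+|\theta-\theta'|N^{w-1}\sum_n|n|\,\|c(n)\|.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{move}]
Call the right-hand side $X$. Let $x\in B_N\subseteq\G_{m-1}$, $|n|\leq N$, and $(y,s)=A_m(n)$. We have $|s|\leq|n|^w$ and $|y_i|\leq|n|^{w_i}$, and every monomial of $R$ has weight $w$ and involves $y$. Hence $|s+R(x,y)|\lesssim|n|N^{w-1}$. Also $x\cdot y\in B_{CN}$. Comparing the phases in \eqref{pi} for $\theta$ and $\theta'$, we get
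\begin{equation*}
\|T^\theta[c]f\|_{L^2(B_N)}\lesssim X\|f\|_{L^2(B_{CN})}.
\end{equation*}
Since $T^\theta[c]$ commutes with $\tau_z$, the same inequality holds with the boxes replaced by $z\cdot B_N$ and $z\cdot B_{CN}$. Square it, sum over $z\in\G_{m-1}$, and use $|B_{CN}|\lesssim|B_N|$.
\end{proof}

At a rational frequency the twist can be put into the coefficients. This is an instance of Fell's absorption principle \cite{Fe}.

\begin{lemma}\label{rational}
For every fraction $a/q$ there is a $q$-periodic sequence $W$ of unitary matrices such that, for all $c$,
\begin{equation*}
\|T^{a/q}[c]\|=\|T_{m-1}[c\otimes W]\|.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{rational}]
Let $\theta=a/q$. The group law has integer coefficients, so it can be reduced modulo $q$. The first formula in \eqref{pi} therefore also defines a unitary representation $\sigma$ of $\G_m$ on the finite-dimensional space $\mathcal W=L^2((\Z/q\Z)^{m-1})$, and $W(n)=\sigma(A_m(n))$ is $q$-periodic. Define a unitary operator on $L^2(\G_{m-1};\mathcal V\otimes\mathcal W)$ by $\mathcal Uf(x)=(\mathrm{Id}\otimes\sigma(x,0))f(x)$. The identity
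\begin{equation*}
\sigma(x,0)\sigma(y,s)=e\big(\theta(s+R(x,y))\big)\sigma(x\cdot y,0)
\end{equation*}
shows that $\mathcal U\,T_{m-1}[c\otimes W]=T^\theta[c\otimes\mathrm{Id}]\,\mathcal U$, and the lemma follows.
\end{proof}

Finally, the twisted operators are small unless $\theta$ is close to a fraction with small denominator. Let $\|\cdot\|_\T$ be the distance to the nearest integer, and define the height of $\theta$ at scale $X\geq1$ by
\begin{equation}\label{height}
h_X(\theta)=\min_{q\in\{1,2,\ldots\}}\big(q+X\|q\theta\|_\T\big).
\end{equation}
Directly from the definition,
\begin{equation}\label{hprop}
1\leq h_X(\theta)\leq2X,\qquad h_X(\theta)\leq p\,h_X(p\theta)\quad\text{for }p=1,2,\ldots.
\end{equation}

\begin{proposition}\label{weyl}
There is $\delta>0$ such that, for every $\theta\in\R$ and every arithmetic progression $P\subseteq[-N,N]\cap\Z$ with difference $q\geq1$,
\begin{equation*}
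\Big\|\sum_{n\in P}\pi_\theta(A_m(n))\Big\|\lesssim qN\,h_{N^w}(\theta)^{-\delta}.
\end{equation*}
\end{proposition}

The proof, in section \ref{oscil}, is independent of section \ref{proofthm}.

\section{Proof of Theorem \ref{Main2}}\label{proofthm}

By \eqref{CZ} and comparison with the integral, the sums $\sum_{|n|\leq N}K(n)$ are bounded. So the mean value $\kappa_j$ of $K$ on $[-2^j,2^j]\cap\Z$ is $O(2^{-j})$. Define functions $K_0,K_1,\ldots$ on $\Z$ by
\begin{equation*}
K_0+\ldots+K_j=(K-\kappa_j)\one_{[-2^j,2^j]},\qquad j=0,1,\ldots.
\end{equation*}
Then $K_j$ is supported in $[-2^j,2^j]$, and \eqref{CZ} gives
\begin{equation}\label{Kj}
\sum_nK_j(n)=0,\qquad\sup_n|K_j(n)|+\sum_n|K_j(n+1)-K_j(n)|\lesssim2^{-j}.
\end{equation}
By summation by parts, for any operators $X(n)$,
\begin{equation}\label{parts}
\Big\|\sum_nK_j(n)X(n)\Big\|\lesssim2^{-j}\max_I\Big\|\sum_{n\in I}X(n)\Big\|,
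\end{equation}
where $I$ runs over the intervals in $[-2^j,2^j]$. We write $K_J=\sum_{j\in J}K_j$.

\begin{proposition}\label{key}
Let $0\leq m\leq m_0$, and let $M$ be a $q$-periodic sequence of matrices with $\|M(n)\|\leq1$. Assume that $\eps\in(0,1]$, that $J\subseteq\{0,1,\ldots\}$ is finite, and that $\|T_m[K_jM]\|\leq\eps$ for all $j\in J$. Then
\begin{equation*}
\|T_m[K_JM]\|\lesssim\eps\log(2q/\eps).
\end{equation*}
\end{proposition}

To deduce Theorem \ref{Main2}, take $m=m_0$, $q=\eps=1$, $J=\{j\geq0:2^j\leq N\}$, and let $M$ be a small positive constant. The hypothesis holds because $\|K_j\|_{L^1(\Z)}\lesssim1$. The conclusion suffices because $\|K\one_{[-N,N]}-K_J\|_{L^1(\Z)}\lesssim1$.

\begin{proof}[Proof of Proposition \ref{key}]
We use induction on $m$. For $m=0$ we have $T_0[K_jM]=\sum_nK_j(n)(M(n)-\overline M)$, where $\overline M$ is the mean of $M$ over a period. By \eqref{parts} this matrix has norm $\lesssim q2^{-j}$, and $\sum_{j\geq0}\min(\eps,q2^{-j})\lesssim\eps\log(2q/\eps)$.

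Let $m\geq1$. By \eqref{planch} it suffices to bound $\|T^\theta[K_JM]\|$ for a fixed $\theta$ such that $\|T^\theta[K_jM]\|\leq\eps$ for all $j\in J$. With $\delta$ as in Proposition \ref{weyl}, put
\begin{equation*}
\Lambda=(2q^2/\eps)^{1/\delta},\qquad\eps_l=2^{-l}\eps,\qquad J_l=\{j\in J:\Lambda^l\leq h_{2^{jw}}(\theta)<\Lambda^{l+1}\}.
\end{equation*}
The sets $J_0,J_1,\ldots$ partition $J$, and $\log\Lambda\approx\log(2q/\eps)$. So it is enough to prove, for every nonempty $J_l$, the summable bound
\begin{equation}\label{block}
\|T^\theta[K_{J_l}M]\|\lesssim\eps_l(l+1)\log\Lambda.
\end{equation}

{\bf Step 1.} Each piece in the block satisfies
\begin{equation}\label{single}
\|T^\theta[K_jM]\|\lesssim\eps_l,\qquad j\in J_l.
\end{equation}
For $l=0$ this is our assumption on $\theta$. For $l\geq1$ use \eqref{parts}, split $I$ into $q$ progressions on which $M$ is constant, and apply Proposition \ref{weyl} to each. This gives the bound $q^2\Lambda^{-\delta l}=q^2(\eps/(2q^2))^l\leq\eps_l$.
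\medskip

{\bf Step 2.} Let $j_\ast=\max J_l$. By \eqref{height} there is a fraction $\theta'=a/q'$ with
\begin{equation*}
q'\leq\Lambda^{l+1},\qquad2^{j_\ast w}|\theta-\theta'|\leq\Lambda^{l+1}.
\end{equation*}
Let $J'=\{j\in J_l:2^{jw}|\theta-\theta'|\leq\eps_l\}$. If $j\in J_l\setminus J'$ then $1\leq2^{(j_\ast-j)w}\leq\Lambda^{l+1}/\eps_l$. There are $O((l+1)\log\Lambda)$ such $j$, so by \eqref{single} their total contribution obeys the bound in \eqref{block}. It remains to treat $J'$, which we may assume nonempty.
\medskip

{\bf Step 3.} Let $W$ be the sequence that Lemma \ref{rational} associates with $\theta'$. Lemma \ref{move} with $N=2^j$, together with \eqref{single}, gives a constant $C\geq1$ such that
\begin{equation*}
\|T_{m-1}[K_jM\otimes W]\|=\|T^{\theta'}[K_jM]\|\leq C\eps_l,\qquad j\in J'.
\end{equation*}
The sequence $C^{-1}M\otimes W$ has period $qq'$, so the induction hypothesis yields
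\begin{equation*}
\|T^{\theta'}[K_{J'}M]\|=\|T_{m-1}[K_{J'}M\otimes W]\|\lesssim\eps_l\log(2qq'/\eps_l)\lesssim\eps_l(l+1)\log\Lambda.
\end{equation*}
To return to $\theta$, use Lemma \ref{move} with $N=2^{\max J'}$. Since $\sum_n|n|\,|K_{J'}(n)|\lesssim N$ and $N^w|\theta-\theta'|\leq\eps_l$, it gives $\|T^\theta[K_{J'}M]\|\lesssim\|T^{\theta'}[K_{J'}M]\|+\eps_l$. This proves \eqref{block}.
\end{proof}

\section{Estimates on exponential sums and their operator analogues}\label{oscil}

It remains to prove Proposition \ref{weyl}. The first two lemmas are forms of classical estimates of Vinogradov and Weyl, without logarithmic losses (compare \cite{GT}); we include their short proofs. The symbol $\E$ denotes an average over a finite set of integers. The exponents $u,v,w$ are positive integers, on which the constants may depend.

\begin{lemma}\label{average}
For every $\delta\in(0,1]$ there is $\delta'>0$ such that
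\begin{equation*}
\E_{|b|\leq N^v}\,h_{N^u}(b\theta)^{-\delta}\lesssim h_{N^{u+v}}(\theta)^{-\delta'}.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{average}]
Put $X=N^u$, $Y=N^v$, $h=h_{XY}(\theta)$, and $t=h^{1/(4u+4v)}$. By \eqref{hprop} we have $t\geq1$ and $1/N+1/h\lesssim t^{-4}$. Dirichlet's theorem gives coprime integers $a,q$ with
\begin{equation*}
1\leq q\leq2XY/h,\qquad|q\theta-a|\leq h/(2XY).
\end{equation*}
Then $h\leq q+h/2$ by \eqref{height}, so $q\geq h/2$. Since $|\theta-a/q|\leq q^{-2}$, any $q$ consecutive integers $n$ include only $O(1+qt/X)$ with $\|n\theta\|_\T\leq t/X$.

If $h_X(b\theta)\leq t$ then $\|pb\theta\|_\T\leq t/X$ for some integer $p\in[1,t]$. Counting the choices of $p$ and of $n=pb$, we see that the number of such $b\in[-Y,Y]$ is
\begin{equation*}
\lesssim t\Big(1+\frac{tY}q\Big)\Big(1+\frac{qt}X\Big)\leq t^3Y\Big(\frac1X+\frac1Y+\frac1q+\frac q{XY}\Big)\lesssim\frac Yt.
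\end{equation*}
The average is therefore $\lesssim t^{-1}+t^{-\delta}$.
\end{proof}

\begin{lemma}\label{scalar}
There is $\delta=\delta(w)>0$ such that, for every real polynomial $Q(n)=\theta n^w+(\text{lower order terms})$ and every set $I$ of at most $N$ consecutive integers,
\begin{equation*}
\Big|\sum_{n\in I}e(Q(n))\Big|\lesssim Nh_{N^w}(\theta)^{-\delta}.
\end{equation*}
For $w=1$ one can take $\delta=1$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{scalar}]
For $w=1$ the sum is geometric, and is $\lesssim N/(1+N\|\theta\|_\T)\leq N/h_N(\theta)$. For $w\geq2$, by induction, the square of the left-hand side is at most
\begin{equation*}
\sum_{|b|\leq N}\Big|\sum_{n\in I\cap(I-b)}e(Q(n+b)-Q(n))\Big|\lesssim N^2\,\E_{|b|\leq N}\,h_{N^{w-1}}(bw\theta)^{-\delta(w-1)}.
\end{equation*}
Apply Lemma \ref{average} to $w\theta$, and remove the factor $w$ by \eqref{hprop}.
\end{proof}

The next lemma extracts cancellation from the relation \eqref{comm}.

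\begin{lemma}\label{heis}
There is $\delta=\delta(u,v)>0$ with the following property. If $U,V$ are unitary operators on a Hilbert space with $UV=e(\alpha)VU$, and $f,\phi$ are unit vectors, then
\begin{equation*}
\E_{1\leq a\leq N^u}\,\E_{1\leq b\leq N^v}|\langle V^bf,U^a\phi\rangle|^2\lesssim h_{N^{u+v}}(\alpha)^{-\delta}.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{heis}]
Put $\phi_a=U^a\phi$. Then
\begin{equation*}
\begin{split}
|\langle V^bf,\phi_a\rangle|^2&=\langle V^bf\otimes V^{-b}\phi_a,\ \phi_a\otimes f\rangle,\\
\langle V^{-b}\phi_a,\phi_a\rangle&=e(ab\alpha)\langle V^{-b}\phi,\phi\rangle.
\end{split}
\end{equation*}
By the Cauchy--Schwarz inequality, the square of the average is at most
\begin{equation*}
\begin{split}
\E_a\big\|\E_bV^bf\otimes V^{-b}\phi_a\big\|^2&=\E_{b,b'}\langle V^{b-b'}f,f\rangle\,\E_a\langle V^{b'-b}\phi_a,\phi_a\rangle\\
&\leq\E_{b,b'}\big|\E_ae(a(b-b')\alpha)\big|\lesssim\E_{|b|\leq N^v}\,h_{N^u}(b\alpha)^{-1}.
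\end{split}
\end{equation*}
The last step is Lemma \ref{scalar} with $w=1$. Now use Lemma \ref{average}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weyl}]
Let $\mu_{m,r}$ be the probability distribution on $\G_m$ of
\begin{equation*}
A_m(n_1)^{-1}\cdot A_m(n_2)\cdot\ldots\cdot A_m(n_{2r-1})^{-1}\cdot A_m(n_{2r}),
\end{equation*}
where $n_1,\ldots,n_{2r}$ are independent and uniform in $[-N,N]\cap\Z$. We prove the proposition by induction on $m$, together with the following assertion: there is $r=r(m)\geq1$ such that, for all $N$,
\begin{equation}\label{flat}
\|\mu_{m,r}\|_{L^2(\G_m)}^2\lesssim N^{-(w_1+\ldots+w_m)}.
\end{equation}
For $m=0$ only \eqref{flat} is needed, and it is trivial. Let $m\geq1$, assume \eqref{flat} for $m-1$, and put $r=r(m-1)$. Steps 1 and 2 prove the proposition for $m$, and Step 3 proves \eqref{flat} for $m$.
\medskip

{\bf Step 1.} Suppose that $m\leq d$, so that $w=m$ and $R=0$. The operator in the proposition is a convolution on $\Z^{m-1}$, with multiplier
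\begin{equation*}
\sum_{n\in P}e(\xi_1n+\ldots+\xi_{m-1}n^{m-1}+\theta n^m).
\end{equation*}
Substitute $n=n_0+qn'$, and cut the range of $n'$ into three intervals of at most $N$ integers. Lemma \ref{scalar} and \eqref{hprop} bound the multiplier by a constant times $Nh_{N^w}(q^w\theta)^{-\delta}\leq q^{w\delta}Nh_{N^w}(\theta)^{-\delta}$. This suffices, since we may take $\delta\leq1/w$.
\medskip

{\bf Step 2.} Suppose that $m>d$, and let $S=(2N+1)^{-1}\sum_{n\in P}\pi_\theta(A_m(n))$. Fix unit vectors $f,\phi\in L^2(\G_{m-1})$ and put
\begin{equation*}
\psi(y)=|\langle\pi_\theta(y,s)f,\phi\rangle|,\qquad y\in\G_{m-1}.
\end{equation*}
This does not depend on $s$. The measure $\mu_{m-1,r}$ is supported in a box $B_{C_1N}\subseteq\G_{m-1}$. Expanding $(S^\ast S)^r$, and using the Cauchy--Schwarz inequality and \eqref{flat} for $m-1$, we get
\begin{equation}\label{expand}
|\langle(S^\ast S)^rf,\phi\rangle|^2\leq\Big(\sum_y\mu_{m-1,r}(y)\psi(y)\Big)^2\lesssim\frac1{|B_N|}\sum_{y\in B_{C_1N}}\psi(y)^2.
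\end{equation}

Take $i,i'$ as in \eqref{bracket}, and set $U=\pi_\theta(g_i)$, $V=\pi_\theta(g_{i'})$, $u=w_i$, $v=w_{i'}$. Then $u+v=w$, and $UV=e(L\theta)VU$ by \eqref{comm}. For $1\leq a\leq N^u$ and $1\leq b\leq N^v$ the elements $g_i^a$ and $g_{i'}^{-b}$ lie in $B_N$, so $B_{C_1N}\subseteq B_{C_2N}\cdot g_i^{-a}\cdot g_{i'}^b$ for a suitable constant $C_2$. Hence
\begin{equation*}
\begin{split}
\sum_{y\in B_{C_1N}}\psi(y)^2&\leq\sum_{y\in B_{C_2N}}\E_{a,b}\,\psi(y\cdot g_i^{-a}\cdot g_{i'}^b)^2\\
&=\sum_{y\in B_{C_2N}}\E_{a,b}|\langle V^bf,U^a\pi_\theta(y,0)^\ast\phi\rangle|^2\lesssim|B_N|\,h_{N^w}(L\theta)^{-\delta},
\end{split}
\end{equation*}
by Lemma \ref{heis}. Insert this in \eqref{expand} and take the supremum over $f$ and $\phi$. In view of \eqref{hprop} we obtain $\|S\|^{4r}\lesssim h_{N^w}(\theta)^{-\delta}$, which proves the proposition for $m$.
\medskip

{\bf Step 3.} Let $c=(2N+1)^{-1}\one_{[-N,N]}$, $Z=T_m[c]^\ast T_m[c]$, and $Z_\theta=T^\theta[c]^\ast T^\theta[c]$. From the definitions, for every $p\geq1$,
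\begin{equation*}
Z^p\one_{\{0\}}(x)=\mu_{m,p}(x^{-1})\ \text{ on }\G_m,\qquad|Z_\theta^p\one_{\{0\}}(x)|\leq\mu_{m-1,p}(x^{-1})\ \text{ on }\G_{m-1}.
\end{equation*}
By the proposition for $m$, we can fix $r'$ such that $\|Z_\theta\|^{2r'}\lesssim h_{N^w}(\theta)^{-3}$. Plancherel's theorem in the last coordinate gives
\begin{equation*}
\|\mu_{m,r+r'}\|_{L^2}^2=\int_0^1\|Z_\theta^{r'}Z_\theta^r\one_{\{0\}}\|_{L^2}^2\,d\theta\lesssim\|\mu_{m-1,r}\|_{L^2}^2\int_0^1h_{N^w}(\theta)^{-3}\,d\theta.
\end{equation*}
Finally,
\begin{equation*}
\int_0^1h_{N^w}(\theta)^{-3}\,d\theta\leq\sum_{q\geq1}\int_0^1\frac{d\theta}{(q+N^w\|q\theta\|_\T)^3}\leq\sum_{q\geq1}\frac1{q^2N^w}\lesssim N^{-w}.
\end{equation*}
Thus \eqref{flat} holds for $m$, with $r(m)=r+r'$. This closes the induction.
\end{proof}

\end{document}
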